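\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\ls}{\lesssim}
\newcommand{\kk}{\mathsf k}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Blow-up for generalized SQG patches]{On the local existence and blow-up for generalized SQG patches with and without a boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider patches for the generalized SQG equation, in which $\al=0$ gives the Euler equation and $\al=1$ gives SQG. First, for every $0<\al<1$, we prove local well-posedness in a weighted $H^2$ class for patches that touch the boundary of the half-plane. Second, we prove finite time singularity formation in this whole range. For patches, the two results were known together only for $\al\le1/3$. Finally, we remove the boundary: for every $n\ge2$ and all small $\al$, there is a single bounded $H^n$ patch in the plane that forms a corner in finite time.
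\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the generalized surface quasi-geostrophic equation
\begin{equation}\label{eq}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp K*\theta,\qquad K(x)=|x|^{-\al},
\end{equation}
where $\nabla^\perp=(-\p_2,\p_1)$. Up to a constant, it interpolates between the 2D Euler equation ($\al=0$) and SQG ($\al=1$). We take $0<\al<1$, the range in which a bounded patch has bounded velocity. A solution is a weakly continuous $\theta\in L^\infty_t(L^1\cap L^\infty)$ that satisfies \eqref{eq} in distributions. On the half-plane $x_2>0$, this is required of the odd extension of $\theta$. A patch solution has the form
\[
\theta(x,t)=\sum_j\theta_j\chi_{D_j(t)}(x),
\]
with finitely many constants $\theta_j\ne0$ and bounded Jordan domains with disjoint closures.

Euler patches stay regular for all time \cite{Ch,BeC}. For $\al>0$, local existence in the plane was proved for $C^\infty$ boundaries in \cite{R,CFMR}, for $H^n$ boundaries with $n\ge3$ in \cite{G}, and for $H^2$ boundaries in \cite{GP}. Solutions with bounded $H^2$ norm and arc-chord constant are unique \cite{CS}. The simulations in \cite{CFMR} suggest that singularities occur.

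Singularities were first proved on the half-plane. Kiselev, Ryzhik, Yao and Zlato\v s \cite{KYZ,KRYZ} obtained local existence and blow-up for $H^3$ patches touching the boundary when $\al<1/12$. Gancedo and Patel \cite{GP} reached $\al<1/3$ in $H^2$; see \cite{MTXX} for other kernels. Jeon and Zlato\v s \cite{JZ} included $\al=1/3$ and explained why $H^2$ regularity is lost at once for larger $\al$. Zlato\v s \cite{Z} extended the blow-up argument to $\al\le1/2$, but for patches with $\al>1/3$ this was conditional on a local theory. His argument breaks down near $\al=0.514$. (Several of these papers write $2\al$ for our $\al$.)

Two kinds of patch singularities are known in the whole plane. In \cite{JZ}, for $\al\le 1/3$, the patches already touch at the initial time. G\'omez-Serrano and Pasquariello \cite{GSP} found unbounded self-similar fronts that form a corner, for $7/4<\al<2$. To our knowledge, no singularity was known for bounded patches that do not touch.

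Our first theorem gives a local theory on the half-plane for all $0<\al<1$. Let $\ka$ be the curvature, and let $F(\Gamma)$ be the arc-chord constant of a closed curve $\Gamma$, that is, the largest ratio of distance along $\Gamma$ to Euclidean distance. For $0\le a<2$ and domains with $H^2$ boundaries put
\[
\|D\|_a=\sum_j\Big(\int_{\p D_j}\frac{\ka^2}{x_2^{a}}\,ds+|\p D_j|+F(\p D_j)+\sup_{D_j}|x|\Big)+\sum_{i\ne j}\frac1{\operatorname{dist}(D_i,D_j)}.
\]
The integrand is taken to be $0$ on $\{x_2=0\}$, where $\ka=0$ almost everywhere.

\begin{thm}\label{local}
Let $0<\al<1$ and $\max\{0,3\al-1\}\le a<2$. For patches in the half-plane with $\|D(0)\|_a<\infty$, there are $t_0>0$ and a unique patch solution on $[0,t_0]$ with $\sup_t\|D(t)\|_a<\infty$. It satisfies $\p D_j\in C([0,t_0];H^2)$. The time $t_0$ depends only on $\al$, $a$, the $\theta_j$ and a bound for $\|D(0)\|_a$.
\end{thm}

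The case $a=0$ is the result of \cite{GP,JZ}. For $\al<1/2$ the theorem covers every $C^{2,1}$ patch. For larger $\al$ it asks for flat contact with the boundary: the graph $x_2=|x_1|^m$ is allowed if $m>1/(1-\al)$. This exponent is natural. Near the boundary $u_1$ contains a term $x_2^{1-\al}$, and the weight makes that term Lipschitz along the curve.

\begin{thm}\label{blowup}
For every $0<\al<1$ there are two $C^\infty$ patches in the half-plane, with $\|D(0)\|_a<\infty$ for all $a<2$, whose solution ceases to exist in finite time. More precisely, there is $t_*<\infty$ such that no patch solution on $[0,t_*]$ that is odd in $x_1$ has this datum, whatever its regularity.
\end{thm}

The scenario is that of \cite{KRYZ}. The proofs in \cite{KRYZ,GP,Z} bound the velocity on a trapezoid inside the patch by the worst configuration outside it. We show instead that the complement of the patch keeps a small density near the origin, so that the worst configuration never occurs. No numerical constants have to be compared.

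The last theorem needs neither a boundary nor a second patch.

\begin{thm}\label{corner}
For every integer $n\ge2$ there is $\al_n>0$ with the following property. For $0<\al<\al_n$, equation \eqref{eq} in $\R^2$ has a patch solution $\chi_{D(t)}$ on a finite interval $[0,t_*)$ such that $\p D(t)$ is bounded in $H^n$ on compact subintervals, $F(\p D(t))$ is bounded on $[0,t_*)$, and
\[
c\,(t_*-t)^{-1/\al}\le\int_{\p D(t)}\ka^2\,ds\le C(t_*-t)^{-1/\al}.
\]
As $t\to t_*$, the boundary converges to a Lipschitz curve with a corner. Near the corner, the tangents of the two sides are within $O(\al^{1/4})$ of two perpendicular directions.
\end{thm}

A right angle generates a hyperbolic strain of size $|x|^{-\al}$, and the rest of the velocity gradient is smaller by a factor of about $\al$. This strain sharpens a rounded corner in finite time. One side of the corner is unstable forward in time, and the other is unstable backward in time. We therefore prescribe the position of each particle at its own time, and find the solution by a degree argument. The extraction of the strain follows Kiselev and \v Sver\'ak \cite{KS}. Using a small parameter to make it dominant is an idea of Elgindi \cite{El}. For Euler patches, corner dynamics are studied in \cite{EJ,EJo}, and infinite time corner formation under an external strain in \cite{De}.

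We prove nothing for $\al\ge1$, where the velocity is infinite on a segment of contact with the boundary. Theorem \ref{corner} gives neither $C^\infty$ data nor an explicit $\al_n$.

Section 2 collects the contour identities. Sections 3, 4 and 5 prove the three theorems, and each has its own auxiliary notation.

\section{Contour Equation and Notation}

Let $K_\ep(x)=(|x|^2+\ep^2)^{-\al/2}$ and $u_\ep=\nabla^\perp K_\ep*\theta$. The \emph{regularized equation} is \eqref{eq} with $u_\ep$ in place of $u$. Its solutions are global, are transported by a smooth flow, and depend continuously on the data. Direct integration gives
\begin{equation}\label{ubound}
\|u\|_{C^{1-\al}}+\|u_\ep\|_{L^\infty}\le C_\al\|\theta\|_{L^1\cap L^\infty},\qquad \|u-u_\ep\|_{L^\infty}\le C_\al\ep^{1-\al}\|\theta\|_{L^\infty}.
\end{equation}
If $\theta$ is odd in $x_i$, then $|u_i|\ls|x_i|^{1-\al}$. By a cutoff, the weak formulation then holds on $\{x_i>0\}$ for Lipschitz test functions that need not vanish on the axis.

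Let $z(s)$ be a positively oriented arclength parametrization of a curve. We write $T=z_s=(\cos\vt,\sin\vt)$, $N=T^\perp$ and $\ka=\vt_s$. A prime denotes evaluation at a second point $s'$, and $r$ is the distance from $s$ to $s'$ along the curve. With $\D=\p_s+\p_{s'}$ we have $\p_s\int f\,ds'=\int\D f\,ds'$. The maximal function is $\M$.

By Green's formula, a patch of strength $\theta_j$ generates the velocity
\[
-\theta_j\int K(x-z')T'\,ds'.
\]
As in \cite{JZ}, we follow geometric quantities. If a curve is carried by a field $v$, and a dot or $\p_t$ denotes the derivative along trajectories, then
\begin{equation}\label{geo}
\p_t\,ds=(v_s\cdot T)\,ds,\qquad\dot\vt=v_s\cdot N,\qquad\dot\ka=v_{ss}\cdot N-2\ka\,v_s\cdot T.
\end{equation}

\section{Proof of Theorem \ref{local}}

Put $k=3/(2-a)$. The hypotheses on $a$ become $k\ge3/2$ and $k-1\ge k\al$. We estimate solutions of the regularized equation, and write $K,u$ for $K_\ep,u_\ep$ until Section \ref{uniq}. Constants depend on $\al$, $a$, the $\theta_j$ and a bound for $\|D\|_a$, but not on $\ep$.

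\subsection{The weight near the boundary}
On a boundary curve let
\[
h=z_2,\qquad\ell=h^{1/k},\qquad W=h^{-a/2}=\ell^{3/2-k},\qquad g=W\ka,
\]
and put $E=\sum_j\int_{\p D_j}g^2\,ds$. The next lemma is a weighted form of an integration by parts from \cite{GP}.

\begin{lemma}\label{hardy}
We have $\|WT_2^2/h\|_{L^2}\le3\|g\|_{L^2}$ and $|T_2|\ls\ell^{k-1}$. In particular $|\ell_s|\ls1$.
\end{lemma}

\begin{proof}
Replacing $h$ by $h+\eta$ and letting $\eta\to0$, we may assume $h>0$. Let $b=WT_2^2/h$. Since $h_s=T_2$ and $|h_{ss}|\le|\ka|$,
\[
\p_s(h_s^3h^{-1-a})=3b\,Wh_{ss}-(1+a)b^2,\qquad|Wh_{ss}|\le|g|.
\]
Integration over the curve gives the first bound. The right side is then bounded in $L^1$, and $h_s$ vanishes somewhere. Hence $|h_s|^3\ls h^{1+a}=\ell^{3k-3}$.
\end{proof}

Let us also check that $C^{2,1}$ patches have $E<\infty$ when $a<1/2$. Near the boundary $|\ka|\sim|h_{ss}|$. A point with $|h_{ss}|=m>0$ is the center of an interval $I$ of length $cm$ on which $|h_{ss}|\sim m$. Since $h\ge0$, we get $\int_Ih_{ss}^2h^{-a}\ls m^{2-3a}|I|\ls|I|$. A covering with bounded overlap gives the claim.

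\subsection{Controlling the kernels}
For now the curves are smooth and $h>0$. Write $\bar z=(z_1,-z_2)$, $\bar K=K(z-\bar z')$ and $H=K(z-z')-\bar K$. A patch of strength one and its image generate on its boundary the velocity
\begin{equation}\label{VU}
V+Ue_1,\qquad V=-\int HT'\,ds',\qquad U=-2\int\bar KT_1'\,ds'.
\end{equation}
Let $\omega$ be the integral of $|\ka|$ over the shorter arc between $s$ and $s'$. Set
\begin{gather*}
L=\ell+\ell'+r,\qquad R=h+h'+r,\qquad\mu=hh'/R^2,\qquad\Lambda=L^{k-3/2}W,\\
G=|g|+|g'|+\M g(s),\qquad Q=r^{-\al}(1+L^{k-1}/R).
\end{gather*}
Then $|z-z'|\sim r$ and $|z-\bar z'|\sim R$. By Lemma \ref{hardy}, $L\sim\ell+r$, and $|\ka|\ls L^{k-3/2}|g|$ along the arc. Therefore
\begin{gather}
\omega^2\ls r,\qquad\omega\ls L^{k-1},\qquad W(\omega/r+|\ka|+|\ka'|)\ls\Lambda G,\label{b1}\\
\max\{1,W/W'\}\le\Lambda,\qquad\Lambda h\le L^k\ls R,\qquad\Lambda|T_2|\ls L^{k-1},\qquad\Lambda\mu\ls1.\label{b2}
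\end{gather}
The kernel $Q$ is symmetric, and
\begin{equation}\label{schur}
\int Q\,ds'\ls1+\ell^{k-1}h^{-\al}+\int r^{k-2-\al}\,ds'\ls1
\end{equation}
because $k-1\ge k\al>\al$. Schur's test and the maximal theorem give $\|\int QG\,ds'\|_{L^2}\ls1$.

\begin{lemma}\label{kernels}
The following bounds hold:
\begin{gather*}
\Lambda|\D H|+|\D\bar K|+|W/W'-1|\,|\p_{s'}H|\ls Q,\qquad W\omega|\D^2H|\ls QG,\\
W|T_2|\,|\D^2\bar K|\ls QG+W|T_2|^3R^{-2-\al}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $q=|z-z'|^2$, $p=4hh'$ and $\varphi(q)=(q+\ep^2)^{-\al/2}$. Then $\bar K=\varphi(q+p)$ and $H=\varphi(q)-\varphi(q+p)$. Separating the cases $p\le q$ and $p>q$ gives $|\p_q^iH|\ls\mu r^{-\al-2i}$. A derivative of $H$ of order $i$ that involves $p$ is $O(R^{-\al-2i})$.

For a unit vector $e$ we have $2e\cdot(T-T')=|e-T'|^2-|e-T|^2$. Writing $z-z'$ as an integral of the tangent, we obtain
\begin{align*}
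|\D q|&\ls r\omega^2,&|\D^2q|&\ls\omega^2+r\omega(|\ka|+|\ka'|),\\
\Lambda|\D p|&\ls L^{2k-1},&|\D^2p|&\ls h'|\ka|+h|\ka'|+|T_2T_2'|.
\end{align*}
Since $r^{-\al}L^{2k-1}R^{-2}\ls Q$, the bounds for $\D H$ and $\D\bar K$ follow.

Next, $|W/W'-1|\ls\Lambda r/L$. This follows from $|\ell_s|\ls1$ if $r\le c\ell$, and from \eqref{b2} otherwise. Also $|\p_{s'}H|\ls\mu r^{-1-\al}+h|T_2'|R^{-2-\al}$. By \eqref{b2} the product is $O(r^{-\al}L^{2k-1}R^{-2})$.

For the second derivative,
\[
|\D^2H|\ls\frac{\mu\big(\omega^2+r\omega(|\ka|+|\ka'|)\big)}{r^{2+\al}}+\frac{|\D^2p|}{R^{2+\al}}+\frac{|\D p|(|\D p|+r\omega^2)}{R^{4+\al}}.
\]
Multiply by $W\omega$ and use \eqref{b1} and \eqref{b2}. The three terms are bounded by $r^{-\al}G$, $L^{2k-1}R^{-2-\al}G$ and $rL^{2k-1}R^{-3-\al}G$, respectively.

Finally, $|T-\bar T'|\le\omega+2|T_2|$ gives
\[
|\D^2\bar K|\ls(\omega^2+T_2^2)R^{-2-\al}+(|\ka|+|\ka'|)R^{-1-\al}.
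\]
The last claim follows from \eqref{b1} and \eqref{b2}.
\end{proof}

\subsection{Evolution of $E$}
By \eqref{geo},
\[
\frac d{dt}\int g^2\,ds=\int\Big(2gW\,u_{ss}\cdot N-g^2\big(3u_s\cdot T+a\,u_2/h\big)\Big)ds.
\]
Consider first the contribution \eqref{VU}. We have $\p_sT_1=-\ka T_2$ and $|\bar KT_2'|\ls1$. So Lemma \ref{kernels} gives $u_s=-\int H\ka'N'\,ds'+O(1)$. Here $|H|\ls\mu r^{-\al}$ and $|N'\cdot T|\ls r^{1/2}$. Moreover $|HT_2'|\ls hQ$. As $\al<1$, we conclude that
\begin{equation}\label{first}
|u_s\cdot T|+|u_2|/h+\|u_s\|_{L^2}\ls1.
\end{equation}

We have $u_{ss}\cdot N=V_{ss}\cdot N-T_2U_{ss}$. After one integration by parts,
\begin{align*}
V_{ss}&=-\int\big(\D^2H\,T'+(2\D H-\p_{s'}H)\ka'N'\big)ds',\\
U_{ss}&=-2\int\big(\D^2\bar K\,T_1'-(2\D\bar K-\p_{s'}\bar K)\ka'T_2'\big)ds'.
\end{align*}
First derivatives of $\bar K$ are $O(R^{-1-\al})$, and $|T_2|\ls h^\al$. Hence
\[
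W|T_2U_{ss}|\ls\int QG\,ds'+W|T_2|^3h^{-1-\al}\ls\int QG\,ds'+WT_2^2/h,
\]
which is bounded in $L^2$ by Lemma \ref{hardy}. Since $|T'\cdot N|\le\omega$, the terms of $WV_{ss}\cdot N$ containing $\D^2H$ and $\D H$ are $O(\int QG\,ds')$. For the remaining term we use the symmetry of $H$:
\[
\iint\frac W{W'}\,\p_{s'}H\,gg'\,N\cdot N'=\iint\Big(\Big(\frac W{W'}-1\Big)\p_{s'}H+\frac12\D H\Big)gg'\,N\cdot N'.
\]
This is bounded by Lemma \ref{kernels}.

The other patches and their images generate a field $w$ with bounded derivatives near the curve, and $w_2$ is odd in $x_2$. So $|w_2|\ls h$ and $|w_{ss}\cdot N|\ls|\ka|+h+|T_2|$. Since $W(h+|T_2|)\ls1$, the bound \eqref{first} holds for the full velocity, and $dE/dt\ls1$.

\subsection{Control of $F$ and existence}
By \eqref{first}, the length of every material arc has bounded logarithmic derivative. The component of $z-z'$ normal to the curve at any intermediate point is $O(r^{3/2})$. Splitting $u_s$ into tangential and normal parts along the arc gives
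\[
|(u-u')\cdot(z-z')|\ls r^2+r^{3/2}\cdot r^{1/2}\|u_s\|_{L^2}\ls r^2.
\]
Hence $dF/dt\ls1$. The remaining terms of $\|D\|_a$ are controlled by \eqref{ubound}. So there is $t_0$, independent of $\ep$, such that
\begin{equation}\label{apriori}
\|D(t)\|_a\ls1,\qquad E(t)\le E(0)+Ct\qquad(0\le t\le t_0).
\end{equation}

For general data, translate the patches upward by a small amount, smooth them, and pass to the limit with $\ep$ fixed. The initial values of $E$ converge. The functional $E=\sup_{\eta>0}\sum\int\ka^2(h+\eta)^{-a}$ is weakly lower semicontinuous, so \eqref{apriori} persists.

Now let $\ep\to0$. The Lagrangian parametrizations are uniformly Lipschitz in both variables, and the constant-speed ones are bounded in $H^2$. By compactness and \eqref{ubound}, a subsequence converges to a patch solution satisfying \eqref{apriori}.

\subsection{Uniqueness}\label{uniq}
We show that every solution $\theta$ with bounded $\|D\|_a$ is the limit of the regularized solutions. The argument follows the error formula for Lipschitz semigroups \cite{Br}. Let $S_\tau$ be the regularized solution operator. After subdividing the time interval, we may assume that $S_\tau\theta(t)$ satisfies \eqref{apriori} for $t,\tau\in[0,t_0]$.

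Fix a test function $\phi$ and a large closed half-disc $B$. Let $\mathbf K(x,y)=\nabla^\perp K_\ep(x-y)-\nabla^\perp K_\ep(x-\bar y)$. For $f\in C^1(B)^*$, the equation
\[
\p_\tau X(x)=\langle f,\mathbf K(X(x),X(\cdot))\rangle,\qquad X_0=\mathrm{id},
\]
is a smooth ODE in $C^1(B;\R^2)$. So $\Phi(\tau,f)=\langle f,\phi\circ X_\tau\rangle$ is smooth near each patch, and $\Phi(\tau,\theta)=\int\phi\,S_\tau\theta$.

The map $t\mapsto\theta(t)$ is $C^1$ into $C^1(B)^*$, with derivative $-\dv(u\theta)$. The semigroup property gives $\p_\tau\Phi=D_f\Phi[-\dv(u_\ep\theta)]$. Hence
\[
\frac d{dt}\Phi(t_0-t,\theta(t))=D_f\Phi[-\dv(w\theta)],\qquad w=u-u_\ep.
\]
We claim that the right side is $O(\|\phi\|_{L^\infty}\|w\|_{L^\infty})$.

By mollification, we may take $w$ smooth, divergence free and tangent to the boundary. Deform $\theta(t)$ by the flow of $w$ and then apply $S_\tau$. Let $\eta$ be the normal component of the resulting first variation of the curves. Then $\eta=w\cdot N$ at $\tau=0$, and the quantity to be estimated is $-\sum_j\theta_j\int\phi\,\eta\,ds$. Linearization of the regularized flow gives
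\[
\p_\tau\eta=-(\p_su_\ep\cdot T)\eta-\sum_i\theta_i\,\p_s\int_{\p D_i}H\eta'\,ds'.
\]
The bounds $|\p_su_\ep\cdot T|\ls1$ and $|\D H|\ls Q$ did not use $h>0$ or more than $H^2$ regularity. On one curve, $2\iint\p_sH\,\eta\eta'=\iint\D H\,\eta\eta'$. Between different curves the kernel is smooth. So $\|\eta\|_{L^2}\ls\|w\|_{L^\infty}$ by \eqref{schur} and Gronwall's inequality, which proves the claim.

By \eqref{ubound}, $\int\phi\,(\theta(t_0)-S_{t_0}\theta(0))=O(\ep^{1-\al})$. The same holds at earlier times, and uniqueness follows.

We may now restart the solution at any time, in either direction. By \eqref{apriori}, $E(t)$ is continuous. In a constant-speed parametrization, $h$ is continuous in time uniformly, and $\ka$ is weakly continuous. Together these give the continuity of $g$, and hence of $\ka$, in $L^2$. \qed

\section{Proof of Theorem \ref{blowup}}

Let $\Q=(0,\infty)^2$. We prove a statement about general weak solutions.

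\begin{prop}\label{fill}
For $0<\al<1$ there are $d_0,t_*>0$ with the following property. Let $\theta$ be a solution on the half-plane for $0\le t\le t_*$, odd in $x_1$, with $0\le\theta\le1$ in $\Q$. Suppose that $\theta(0)$ equals $1$ on $(d_0,3)\times(0,3)$ and vanishes on $\Q\setminus(0,4)^2$. Then $\theta(t_*)=1$ almost everywhere on $\{0<x_2<x_1<1\}$.
\end{prop}

To deduce Theorem \ref{blowup}, choose a $C^\infty$ domain with
\[
(d_0,3)\times(0,3)\subset D_1\subset(d_0/2,4)\times(0,4).
\]
Let it meet the boundary in one segment and leave it like $h=e^{-1/s}$ at both ends. Give $D_1$ strength $1$ and its mirror image $D_2$ strength $-1$. The solution from Theorem \ref{local} is odd by uniqueness. In any odd patch solution, $D_1(t)$ is disjoint from its mirror image, and so it stays in $\Q$. Proposition \ref{fill} then puts the origin in the closures of both patches at time $t_*$, a contradiction.

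We turn to the proof of the proposition. Constants depend only on $\al$. We choose small numbers $\eta$, $r_*$, $r_1$ and $d_0$, in this order. Define $R(t)$ by
\[
R(0)=2d_0/\eta,\qquad\dot R=-\tfrac\eta{128}R^{1-\al},
\]
and let $t_*$ be the time at which $R$ vanishes. By \eqref{ubound}, $|u|\le C_0$. Since $t_*\to0$ as $d_0\to0$, we can arrange that $d_0+C_0t_*\le\eta r_1/2$.

Let $\chi$ be a smooth cutoff that equals $1$ on $[0,1]^2$ and vanishes in $\Q$ outside $[0,2]^2$. In $\Q$ write
\[
\theta=1-\varrho-\varrho_\infty,\qquad\varrho=\chi(1-\theta).
\]
By finite speed of propagation, $\varrho$ is supported in $\{x_1\le d_0+C_0t\}$. It satisfies $\p_t\varrho+u\cdot\nabla\varrho=f$, where $f$ is bounded and supported in $\{x_1<1\le x_2\le2\}$. Put
\[
M_r(t)=\int_\Q e^{-x_2/r}\varrho\,dx.
\]
Our bootstrap assumption is
\begin{equation}\label{boot}
M_r(t)\le\eta r^2\qquad\text{for all }r\ge R(t).
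\end{equation}
It gives $\int_{|y|\le r}\varrho\ls\eta r^2$ for $r\ge R$. By rearrangement and a dyadic sum, for $d\ge R$ and every $x$,
\begin{equation}\label{dens}
\int_{|y|\le4d}\frac{\varrho(y)\,dy}{|x-y|^{1+\al}}+d\int_{|y|\ge2d}\frac{\varrho(y)\,dy}{|y|^{2+\al}}\ls\eta^{\frac{1-\al}2}d^{1-\al}.
\end{equation}

Let $H(x,y)=K(x-y)-K(x-\bar y)$ and $\tilde y=(-y_1,y_2)$. Then $u=\int_\Q\nabla_x^\perp G\,\theta\,dy$, with $G=H(x,y)-H(x,\tilde y)$. For $x,y\in\Q$ we have $|\nabla_xG|\ls|x-y|^{-1-\al}$, and $|\nabla_xG|\ls|x||y|^{-2-\al}$ when $|y|\ge2|x|$. Moreover,
\begin{equation}\label{Hb}
|\p_{x_1}H|\ls\frac{\min\{1,x_2/|x-y|\}}{|x-y|^{1+\al}},\qquad-\p_{x_1}[H(x,\tilde y)]\ge0,
\end{equation}
and integration in $y_1$ gives
\begin{equation}\label{Hint}
\int_\Q\p_{x_1}H\,dy=-\int_\Q\p_{x_1}[H(x,\tilde y)]\,dy=2\int_0^{x_2}\frac{d\xi}{(x_1^2+\xi^2)^{\al/2}}\ge\frac{2x_2}{|x|^\al}.
\end{equation}
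So the velocity $u^0$ generated by $\theta\equiv1$ in $\Q$, which is the analogue of the flow in \cite{BC}, satisfies $u_2^0\ge0$ and, by symmetry, $u_1^0\le-4x_1|x|^{-\al}$.

\begin{lemma}\label{wedge}
As long as \eqref{boot} has held, $\varrho$ is supported in $\{x_1\le\max(R,x_2)\}$.
\end{lemma}

\begin{proof}
For $R\le|x|\le r_*$, the bound \eqref{dens} gives
\[
|u-u^0|\le C\eta^{\frac{1-\al}2}|x|^{1-\al}+C|x|\le\tfrac12|x|^{1-\al}.
\]
Let $\zeta=(x_1-\max(R,x_2))_+$. Where $\zeta\varrho>0$ we have $R\le|x|\le\sqrt2x_1\le r_*$. There $u_1\le-2|x|^{1-\al}$, while $-u_2$ and $|\dot R|$ are at most $|x|^{1-\al}$. Hence $\p_t\zeta+u\cdot\nabla\zeta\le0$. Also $\zeta f=0$. So $\int\zeta\varrho$ is nonincreasing, and it vanishes initially.
\end{proof}

The next lemma localizes the monotonicity of the center of mass from \cite{ISG}, using the symmetrization of \cite{S}.

\begin{lemma}\label{decay}
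Suppose that \eqref{boot} has held up to time $t$, that $R\le r\le r_1$, and that $M_r\ge\eta r^2/2$. Then $\p_tM_r\le-\eta^2r^{2-\al}/64$.
\end{lemma}

\begin{proof}
Let $w=e^{-x_2/r}$ and $d=\max(x_2,r)$. On the support of $\varrho$ we have $|x|\le\sqrt2d$, by Lemma \ref{wedge}. There $\int|\p_{x_1}H|\varrho_\infty\,dy\ls x_2$. Indeed, either $x$ is at distance at least $1/2$ from the support of $\varrho_\infty$, or $x_2\gtrsim1$. The image term in \eqref{Hb} is nonnegative, so \eqref{Hint} gives
\[
u_2(x)\ge x_2d^{-\al}-Cx_2-\int\p_{x_1}H\,\varrho(y)\,dy.
\]
The kernel $\p_{x_1}H$ is antisymmetric in $(x,y)$. Hence
\[
\Big|\iint w(x)\,\p_{x_1}H\,\varrho(x)\varrho(y)\Big|\le\iint_{x_2<y_2}w(x)\min\Big\{1,\frac{|x-y|}r\Big\}|\p_{x_1}H|\,\varrho(x)\varrho(y).
\]
By \eqref{Hb}, the product of the minimum and $|\p_{x_1}H|$ is at most $C(x_2/d)|x-y|^{-1-\al}$. For $|y|\ge4d$ it is at most $Cx_2|y|^{-2-\al}$. By \eqref{dens}, its integral against $\varrho(y)$ is at most $\frac14x_2d^{-\al}$ when $\eta$ is small. Choose $r_*$ with $Cr_*^\al\le1/4$. Then
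\[
\int w\varrho u_2\,dx\ge\frac12\int w\varrho\,x_2d^{-\al}\,dx-Ce^{-r_*/r}.
\]
By Lemma \ref{wedge}, the strip $x_2\le\eta r/4$ contributes at most $\eta r^2/4$ to $M_r$. Outside it, $x_2d^{-\al}\ge\eta r^{1-\al}/4$. Therefore
\[
\p_tM_r=-\frac1r\int w\varrho u_2+\int wf\le-\frac{\eta^2}{32}r^{2-\al}+\frac Cre^{-r_*/r}.
\]
This proves the lemma if $r_1$ is small.
\end{proof}

We can now close the bootstrap. We always have $M_r\le(d_0+C_0t)r$. So $M_r\le\eta r^2/2$ for $r\ge r_1$, and also for $r\ge R(0)$ at time zero.

Fix $0<r\le r_1$. Put $\bar r(t)=\max(r,R(t))$ and $Y=M_{\bar r}/\bar r^2$. The quantity $M_r$ increases with $r$, and $\bar r$ is nonincreasing. So while \eqref{boot} holds and $Y\ge\eta/2$,
\[
\dot Y\le-\frac{\eta^2}{64}\bar r^{-\al}+2\eta\cdot\frac\eta{128}\bar r^{-\al}=0.
\]
Thus \eqref{boot} holds with $\eta/2$ in place of $\eta$. By continuity it holds on $[0,t_*)$. Letting $t\to t_*$ in Lemma \ref{wedge} proves Proposition \ref{fill}. \qed

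\section{Proof of Theorem \ref{corner}}

We reverse time. Thus we look for a solution $-\chi_{D(t)}$ on $0<t\le t_0=\al^3$ that is singular at $t=0$. Until Section \ref{higher}, constants depend only on $n$, and $o(1)$ tends to zero with $\al$, uniformly in all other parameters.

\subsection{The construction}
Put $J=\operatorname{diag}(1,-1)$ and
\[
\mu=\frac{n+1}{n-1},\quad\la=(\mu\al t)^{1/\al},\quad\rho=\sqrt{|x|^2+\la^2},\quad\tau=t\rho^{-\al},\quad v^0=\rho^{-\al}Jx.
\]
Then $\dot\la=\mu\la^{1-\al}$, $\tau\le1/\al$ and $\nabla v^0=\rho^{-\al}(J+O(\al))$. Fix $0<\vt_0<1/2$ such that
\begin{equation}\label{gap}
(2j+1)\cos2\vt_0>(2j-3)\mu\qquad(2\le j\le n).
\end{equation}
This is possible because $(2n+1)(n-1)-(2n-3)(n+1)=2$. The model for the rounded corner is $P(\xi)=(\xi,b\max(-\xi,0)^n)$. We take $b>0$ so small that its tangent angle lies in $[-\vt_0/2,0]$ for $\xi\ge-3$. The choice of $\mu$ gives
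\begin{equation}\label{profile}
P-\mu^{-1}JP=(1-\mu^{-1})\,\xi P_\xi.
\end{equation}

Fix $0<t_1<t_0/2$ and put $\ep=\la(t_1)$. We write $K$ for $K_\ep$, so that $|D^mK(x)|\ls\al|x|^{-m-\al}$ for $1\le m\le n+1$. The \emph{source} is a closed curve $\g\mapsto(Z(\g),\hat t(\g))$ in space-time, made of four consecutive pieces.
\begin{itemize}
\item[$S_1$:] $\hat t=t_1$, and $Z$ follows $\la(t_1)P$ from $\xi=-1$, through the origin, to $(1,0)$.
\item[$S_2$:] $Z$ follows the axis from $(1,0)$ to $(2,0)$, while $\hat t$ increases from $t_1$ to $t_0$. Here $\hat t_\g\ls t_0$, and $\hat t_\g>0$ in the interior.
\item[$S_3$:] $\hat t=t_0$. The point $Z$ runs counterclockwise along a simple arc in $\{1\le|x|\le3\}$ to the point of $\la(t_0)P$ of modulus one near $(0,1)$. It then follows $\la(t_0)P$ to $\xi=-3$.
\item[$S_4$:] $Z=\la(\hat t)P(\xi)$, where $(\xi,\log\la(\hat t))$ moves at unit speed from $(-3,\log\la(t_0))$ to $(-1,\log\la(t_1))$. Here $\xi_\g\ge0$, $\hat t_\g<0$ in the interior, and $\xi=-2$ except near the two rounded ends.
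\end{itemize}
We choose the junctions smoothly, and the arc in $S_3$ with uniform bounds on its derivatives and arc-chord constant. With logarithmic parameters on $S_1$ and $S_3$, the source is in $W^{n,\infty}$ and
\begin{equation}\label{source}
|\p_\g^lZ|\ls\rho,\quad|\p_\g^l\hat t|\ls\rho^\al\quad(1\le l\le n),\qquad|Z_\g|\sim\rho\ \text{ off }S_4.
\end{equation}
Each dyadic range of $\rho$ corresponds to a set of labels $\g$ of measure $O(1)$.

Let $\mathcal X$ be the space of fields $v\in C^2(\overline B_{10}\times[t_1,t_0])$ with $v(0,t)=0$. Given $v\in\mathcal X$, define closed curves $\Gamma(t)=z(\cdot,t)$ by
\begin{equation}\label{streak}
\dot z=v(z,t),\qquad z(\g,\hat t(\g))=Z(\g).
\end{equation}
The origin stays on $\Gamma(t)$, and we measure $s$ from it. Put
\[
u(x,t)=\int_{\Gamma(t)}K(x-z')T'\,ds',\qquad\mathcal F(v)=u-u(0,t).
\]
A fixed point of $\mathcal F$ gives a solution of the regularized equation in a moving frame.

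We need three comparison functions. For a large absolute constant $A$, let
\[
w(\tau)=(1+\tau/A)^{1/2},\qquad w_-=\tfrac12(1+A^{-1})w,\qquad w_+=(1-\tfrac12e^{-2\tau})w_-.
\]
They are increasing, $\tau\p_\tau w_\pm\ls w_\pm$, and
\begin{equation}\label{weights}
2w_\pm\pm\p_\tau w_\pm\ge\Big(1+\frac1{2A}\Big)w,\qquad\frac1\tau\int_0^\tau(w_++w_-)\le\Big(1-\frac1A\Big)w(\tau).
\end{equation}
The first inequality follows from $0\le\p_\tau w\le w/(2A)$. For the second, write $w_++w_-=(1+A^{-1})(1-\frac14e^{-2\tau})w$. If $\tau\le\sqrt A$, the mean of $\frac14e^{-2\tau}$ is at least $c/\sqrt A$. If $\tau\ge\sqrt A$, the mean of $w$ is at most $w(\tau/2)\le(1-c/\sqrt A)w(\tau)$.

Put $\delta=\al^{3/4}$, so that $\delta w\ls\al^{1/4}$. Let $I=I(s)$ be the arc $\{s':r\le\rho(s)/4\}$. Let $\OO$ be the set of $v$ with $\|v\|_{\mathcal X}<R_0$ for which every $\Gamma(t)$ is a regular simple curve in $B_{10}$ satisfying
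\begin{gather}
F(\Gamma)+|\Gamma|<C_1,\tag{H1}\\
|\p_s(v-v^0)|<\delta w(\tau)\rho^{-\al}+2,\tag{H2}\\
\rho\int_I\ka^2\,ds'<\al^{-3}.\tag{H3}
\end{gather}
The constants $C_1=C_1(n)$ and $R_0=R_0(n,\al,t_1)$ are fixed below. The set $\OO$ is open and bounded. We will show that $v^0\in\OO$, and that
\begin{equation}\label{homotopy}
v=\sigma\mathcal F(v)+(1-\sigma)v^0,\qquad0\le\sigma\le1,
\end{equation}
has no solution on $\p\OO$.

\subsection{Control of the tangent and of $F$}
Let $\Gamma_R$ consist of the labels from the origin to the end of $S_1$. Let $\Gamma_L$ consist of the labels from the point where $S_3$ enters the unit disc to the origin. Put
\[
\Gamma^+(t)=\{\hat t<t\},\qquad\Gamma^-(t)=\{\hat t>t\},\qquad\beta=\vt+\pi/2.
\]
A label is \emph{inner} if $\rho^\al<\al$ at its source point, and \emph{outer} otherwise.

\begin{lemma}\label{angles}
Let $v=v^0$, or let $v$ satisfy \textup{(H1)} and \textup{(H2)} with non-strict inequalities. Then $|z_\g|\sim\rho$ on the source, $\Gamma\subset B_4$, and $F(\Gamma)+|\Gamma|$ is bounded by a constant independent of $C_1$. Moreover, for some $\nu=\nu(n)>0$,
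\begin{enumerate}
\item[(a)] $|\vt|\le\delta w_+$ on $\Gamma_R$;
\item[(b)] $|\vt|\le\vt_0$ at the inner labels of $\Gamma^+$;
\item[(c)] $|\beta|\le\delta w_-+C\al+C(\la/\rho)^\nu$ on $\Gamma_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating (H2) from the origin and using (H1) gives $|v-v^0|\ls(\al^{1/4}\rho^{-\al}+1)|z|$ on $\Gamma$. This is the only use of (H1), and the bound is trivial for $v=v^0$. Hence
\begin{equation}\label{crude}
|v|\ls\rho^{-\al}|z|,\qquad|v_s|\ls\rho^{-\al},\qquad|\dot\rho|\ls\rho^{1-\al}.
\end{equation}
So $\rho^\al$ changes by $O(\al^4)$ along a trajectory. On the source, $z_\g=Z_\g-\hat t_\g v$. For outer labels $t_0\rho^{-\al}\ls\al^2$. Their $z$ and $z_\g$ therefore agree with $Z$ and $Z_\g$ up to a relative error $O(\al^2)$, which proves (a) and (c) for them.

For inner labels $1\le2\al\rho^{-\al}$. Thus $v=\rho^{-\al}(Jz+o(1)|z|)$, and
\begin{equation}\label{inner}
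|v_s-\rho^{-\al}JT|\le(1+o(1))\delta w\rho^{-\al},\qquad|\dot\rho|\le(\mu+o(1))\rho^{1-\al}.
\end{equation}
Since $\mu>1$, every label away from the origin satisfies
\begin{equation}\label{drift}
\frac d{dt}\log\frac\la{|z|}\gtrsim\la^{-\al}.
\end{equation}
In particular $|z|\ge\la$ on $\Gamma^-$, and $|z|\ls\la$ on $\Gamma^+\cap\Gamma_L$.

On $S_4$, put $y=\log\la(\hat t)$. By \eqref{profile},
\[
z_\g=\la\big[(\xi_\g+(1-\mu^{-1})\xi y_\g)P_\xi+o(1)\big].
\]
Both $\xi_\g$ and $\xi y_\g$ are nonnegative, and their sum is comparable to one. So $|z_\g|\sim\rho$, and the tangent is that of $P$ up to $o(1)$.

For inner labels, \eqref{geo} and \eqref{inner} give
\[
\rho^\al\dot\vt=-\sin2\vt+\mathsf e=\sin2\beta+\mathsf e,\qquad|\mathsf e|\le(1+o(1))\delta w.
\]
This proves (b). Since $\rho^\al\dot\tau=1+O(\al\tau)$, we also have $\rho^\al\dot w_\pm=\p_\tau w_\pm+O(\al)w$. By \eqref{weights}, $\pm\delta w_+$ are barriers for $\vt$ forward in time. This proves (a), because $\vt=0$ on $\Gamma_R$ at time $t_1$.

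It remains to prove (c) on $\Gamma^-$, where we argue backward in time. At the source, $0<\beta\le\pi/2-c$ and $\beta\ls(\la/\rho)^{1/2}$. The inequality $\beta\le\pi/2-c$ persists, and $-\delta w_-$ is a lower barrier by \eqref{weights}. Put
\[
q=C_2\max(\la/\rho,\al^{1/\nu})^\nu,
\]
where $\nu\le1/2$ and $C_2$ is so large that $\beta<q$ at the source. When $\la/\rho\ge\al^{1/\nu}$ we have $\la^{-\al}=(1+o(1))\rho^{-\al}$. So $\rho^\al\dot q\le7\nu q$ in all cases. At a contact point $\beta=\delta w_-+q\le\pi/2-c$, concavity gives
\[
\sin2\beta\ge\sin(2\delta w_-)+c_2q
\]
with $c_2=c_2(n)>0$. If $7\nu\le c_2$, then \eqref{weights} yields $\dot\beta>\delta\dot w_-+\dot q$ there. So $\delta w_-+q$ is an upper barrier, and (c) follows.

On $\Gamma_L\cup\Gamma_R$ we have shown that $-\pi/2-o(1)\le\vt\le\vt_0$. This arc is therefore a Lipschitz graph in suitable axes. The part of $\Gamma$ outside $B_{1/4}$ is $C^1$-close to the corresponding part of $Z$. The bounds on $F$ and on the length follow.
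\end{proof}

Fix $C_1$ larger than the constant in the lemma. The lemma also shows that every $v\in\overline\OO$ has regular curves in $B_{10}$ satisfying the non-strict versions of (H1)--(H3). On them $\rho\sim\la+|s|$. With $\ell=\al^4\rho$, hypothesis (H3) gives $|T-T'|\le(r/\ell)^{1/2}$ on $I$. Consequently
\begin{equation}\label{osc}
\al\int_{r\le\rho/2}\frac{|T-T'|}{r^{1+\al}}\,ds'\ls\al|\log\al|\,\rho^{-\al}.
\end{equation}

\subsection{Controlling the velocity}

\begin{lemma}\label{velocity}
If $v\in\overline\OO$, then $|\p_s(u-v^0)|\le(1-\frac1{2A})\delta w\rho^{-\al}+\frac32$ on $\Gamma$.
\end{lemma}

\begin{proof}
We have $u_s=\int(\nabla K(z-z')\cdot T)\,T'\,ds'$. Put $\rho_*=\al^{-1-1/\nu}\rho$. Both $\ell^{-\al}$ and $\rho_*^{-\al}$ equal $(1+O(\al|\log\al|))\rho^{-\al}$.

For $r\le\ell$, we replace the integrand by $(\nabla K\cdot T')T=-\p_{s'}K\,T$, with an error controlled by \eqref{osc}. The resulting boundary terms add up to $O(\al\ell^{-\al})$, since $K$ is radial. The region $\ell\le r\ls\rho_*$ contributes
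\[
O\Big(\al\int_\ell^{C\rho_*}r^{-1-\al}\,dr\Big)=O(\al|\log\al|\,\rho^{-\al}).
\]
All these errors are $o(\delta)\rho^{-\al}$. If $\rho_*\ge1/2$, this covers the whole curve. In that case $\rho^{-\al}=1+o(1)$ and the lemma follows.

Otherwise, the region $|z'|\ge1/2$ contributes $O(\al)$. There remain the parts of $\Gamma_R$ and $\Gamma_L$ on which $y=|z'|\in[\rho_*,1/2]$. On them
\[
\nabla K(z-z')=\al y^{-1-\al}\big(z'/y+O(\al)\big).
\]
Write $z'$ as the integral of the tangent from the origin. The part inside $B_{\al y}$ contributes $O(\al y)$. On the rest, $\tau\le(1+o(1))ty^{-\al}$ and $(\la/\rho)^\nu\le\al$. By Lemma \ref{angles}, on $\Gamma_R$ both $T'$ and $z'/y$ make an angle at most $(1+o(1))\delta w_+(ty^{-\al})$ with $e_1$. On $\Gamma_L$ the same holds for $-T'$ and $z'/y$, with $e_2$ and $w_-$.

So $y$ parametrizes both arcs, and $T'\otimes(z'/y)\,ds'$ equals
\[
(e_1\otimes e_1+\mathsf E_+)\,dy\ \text{ on }\Gamma_R,\qquad(-e_2\otimes e_2+\mathsf E_-)\,dy\ \text{ on }\Gamma_L.
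\]
To first order in the two angles, $\mathsf E_\pm$ is the antidiagonal matrix whose entries are these angles, up to sign. Its operator norm is therefore at most $(1+o(1))\delta w_\pm(ty^{-\al})$.

The main terms give $(\rho_*^{-\al}-2^\al)JT$. After the substitution $y\mapsto ty^{-\al}$, the errors are at most
\[
(1+o(1))\frac\delta t\int_0^\tau(w_++w_-)\le(1+o(1))\Big(1-\frac1A\Big)\delta w\rho^{-\al},
\]
by \eqref{weights}. Since $\p_sv^0=\rho^{-\al}(JT+O(\al))$, the lemma follows.
\end{proof}

\subsection{Evolution of the curvature}
In this subsection, either $v\in\overline\OO$ solves \eqref{homotopy}, or $v=v^0$ and $\sigma=0$. Put
\[
\mathsf a=v_s\cdot T,\qquad\mathsf A(s,s')=(\nabla K(z-z')\cdot T)\,N\cdot N'.
\]
The following energy estimate will be used at every order.

\begin{lemma}\label{energy}
Let $2\le j\le n$. Suppose that a bounded function $\kk$ on the curves satisfies
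\[
\dot\kk=-(j+1)\mathsf a\kk+\sigma\int_I\mathsf A\kk'\,ds'+\mathcal R_1+\mathcal R_2,
\]
where $|\mathcal R_1|\ls\al|\log\al|\,\rho^{-\al}\M(\kk\chi_I)$ and $\|\mathcal R_2\|_{L^2(I)}\le\Theta\rho^{3/2-j-\al}$. Suppose also that $|\kk|\le\Theta\rho^{1-j}$ on the source. Then $\rho^{j-3/2}\|\kk\|_{L^2(I)}\ls\Theta/\al$.
\end{lemma}

\begin{proof}
For $t_1<t<t_0$, the arcs $\Gamma^\pm(t)$ have two common endpoints, which lie on the source. Let $d$ be the distance along $\Gamma$ to the nearer one. For $\rho_0>0$, put
\[
\Omega=\min(\rho/\rho_0,\rho_0/\rho)^\al,\qquad\phi=2-\min\{1,d/(c_3\rho)\}^{1/2},
\]
and
\[
m=\rho^{2j-3}\Omega\,\phi\cdot\begin{cases}\exp(-t/t_0)&\text{on }\Gamma^+,\\\exp(t/t_0+B(\la/\rho)^\nu)&\text{on }\Gamma^-.\end{cases}
\]
Here $c_3$ is a small constant and $B$ is a large one, so $m\sim\rho^{2j-3}\Omega$. We claim that on $\Gamma^\pm$
\begin{equation}\label{damping}
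\pm\big(\dot m/m-(2j+1)\mathsf a\big)\le-c\rho^{-\al}\big(1+(\rho/d)^{1/2}\big).
\end{equation}

We first check this without $\phi$ and without the term $(\rho/d)^{1/2}$. We have $|\dot\Omega|\ls\al\rho^{-\al}\Omega$. By \eqref{drift}, $\frac d{dt}\log(\la/\rho)\gtrsim\la^{-\al}\ge\rho^{-\al}$ on $\Gamma^-$. So the factor containing $B$ has the good sign, as do the factors $\exp(\mp t/t_0)$.
\begin{itemize}
\item For outer labels, all other rates are $O(1/\al)$, and $1/t_0=\al^{-3}$ dominates them.
\item For inner labels, $\rho^\al\mathsf a=\cos2\vt+o(1)$. On $\Gamma^+$ the claim follows from \eqref{gap}, \eqref{inner} and Lemma \ref{angles}(b).
\item For inner labels on $\Gamma^-$, Lemma \ref{angles}(c) gives $-\rho^\al\mathsf a\ge1-o(1)-C(\la/\rho)^\nu$. The last term is absorbed by taking $B$ large, and \eqref{gap} applies again.
\end{itemize}
The endpoints move relative to the particles with speed $|z_\g/\hat t_\g|\gtrsim\rho^{1-\al}$, in the direction that enlarges $\Gamma^+$. By \eqref{crude}, $\pm\frac d{dt}(d/\rho)\gtrsim\rho^{-\al}$ where $d<c_3\rho$. The derivative of $\phi$ therefore supplies the remaining term in \eqref{damping}.

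Define
\[
\mathcal N(t)=\int\rho^{2j-3-\al}\,\Omega\,\big(1+(\rho/d)^{1/2}\big)\kk^2\,ds.
\]
Let $\tilde m$ be $m\chi_{\Gamma^+}$ or $m\chi_{\Gamma^-}$. For $r\le\rho/2$,
\[
|\tilde m-\tilde m'|\ls\rho^{2j-3}\Omega\big((r/\rho)^{1/2}+(r/d)^{1/2}\big),
\]
because $r\ge d$ when the two points lie on different arcs. Also
\[
|\mathsf A(s,s')+\mathsf A(s',s)|\ls\al r^{-1-\al}|T-T'|.
\]
The conditions $s'\in I(s)$ and $s\in I(s')$ differ only where $r\sim\rho$. So the symmetrization of the kernel $\tilde m\mathsf A\chi_{I(s)}(s')$ is supported in $r\le\rho/2$ and is bounded by
\[
C\al\rho^{2j-3}\Omega\,r^{-1-\al}\big(|T-T'|+(r/\rho)^{1/2}+(r/d)^{1/2}\big).
\]
Using $2|\kk\kk'|\le\kk^2+\kk'^2$ and \eqref{osc}, we obtain
\[
\sigma\Big|\int\tilde m\kk\int_I\mathsf A\kk'\,ds'\,ds\Big|\ls\al|\log\al|\,\mathcal N.
\]
The maximal theorem, applied on dyadic ranges of $\rho$, gives the same bound for $\int m|\kk\mathcal R_1|$. For any $\eta>0$,
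\[
\int m|\kk\mathcal R_2|\,ds\le\eta\mathcal N+C_\eta\Theta^2\int_\la^\infty\Omega(y)y^{-1-\al}\,dy.
\]
The condition $\la(t)\le y$ means $t\le y^\al/(\mu\al)$, and $\int\Omega(y)\,dy/y=2/\al$. So the time integral of the last term is $O(\Theta^2\al^{-2})$. On the source,
\[
\int m\kk^2|z_\g|\,d\g\ls\Theta^2\int\Omega\,d\g\ls\Theta^2/\al.
\]

Now integrate $\p_t(m\kk^2|z_\g|)$, using \eqref{damping}, from $\hat t(\g)$ forward to $t_0$ and from $\hat t(\g)$ backward to $t_1$. Then integrate in $\g$. The integral $\int\mathcal N\,dt$ is finite, so the small terms can be absorbed. This gives $\int\mathcal N\,dt\ls\Theta^2\al^{-2}$. Integrating instead from $\hat t(\g)$ to a fixed time $t$ gives $\int m\kk^2\,ds\ls\Theta^2\al^{-2}$ at that time. To finish, take $\rho_0$ to be the value of $\rho$ at the center of $I$.
\end{proof}

\begin{lemma}\label{curvature}
We have $\rho\int_I\ka^2\,ds'\ls\al^{-2}$.
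\end{lemma}

\begin{proof}
We apply Lemma \ref{energy} with $j=2$ and $\kk=\ka$. By \eqref{geo},
\[
\dot\ka=-3\mathsf a\ka+\ka\dv v+D^2v(T,T)\cdot N.
\]
Here $\dv v=O(\al\rho^{-\al})$ and $D^2v^0=O(\rho^{-1-\al})$. If $\sigma>0$, we must also consider
\[
D^2u(T,T)\cdot N=\int D^2K(z-z')(T,T)\,(T'\cdot N)\,ds'.
\]
The complement of $I$ contributes $O(\rho^{-1-\al})$. On $I$, write
\[
D^2K(T,T)=-\p_{s'}(\nabla K\cdot T)+D^2K(T,T-T').
\]
After an integration by parts, the first term gives $\int_I\mathsf A\ka'\,ds'+O(\rho^{-1-\al})$. The second is at most $C\al\int_Ir^{-2-\al}|T-T'|^2\,ds'$. Since $|T-T'|\ls r\M(\ka\chi_I)$, it is of type $\mathcal R_1$ by \eqref{osc}.

It remains to bound $\ka$ on the source. We first show that
\begin{equation}\label{acc}
|\ddot z|\ls\rho^{1-2\al}.
\end{equation}
The contribution of $v^0$ is bounded directly by \eqref{crude}. That of $\mathcal F(v)$ is
\[
\int\big(K(z-z')-K(z')\big)v_s'\,ds'+\int\big(\nabla K(z-z')\cdot(v-v')-\nabla K(z')\cdot v'\big)T'\,ds'.
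\]
By \eqref{crude}, $|v_s'|\ls|s'|^{-\al}$ and $|v-v'|\ls r^{1-\al}$. For $|z'|\le2\rho$, the integrands are $O(r^{-2\al}+|s'|^{-2\al})$. For $|z'|\ge2\rho$, the mean value theorem bounds them by $C\al\rho^{1-\al}|z'|^{-1-\al}$. This proves \eqref{acc}.

Differentiating the second equation of \eqref{streak} twice gives
\[
z_{\g\g}=Z_{\g\g}-2\hat t_\g\dot z_\g-\hat t_\g^2\ddot z-\hat t_{\g\g}\dot z=O(\rho).
\]
Hence $|\ka|\ls1/\rho$ on the source, and Lemma \ref{energy} applies with $\Theta\ls1$.
\end{proof}

\subsection{The fixed point}
An integration by parts gives
\[
\p_tu(x,t)=\int\big((\nabla K(x-z)\cdot z_\g)\dot z-(\nabla K(x-z)\cdot\dot z)z_\g\big)\,d\g.
\]
The kernel is smooth. So the space-time derivatives of $u$ of order $l$ are bounded in terms of $\ep$, the length of $\Gamma$, and the derivatives of $v$ of order less than $l$. It follows that $\mathcal F$ is continuous and compact on $\overline\OO$. It also follows that solutions of \eqref{homotopy} in $\overline\OO$ are smooth, and are bounded in $\mathcal X$ independently of $R_0$. Fix $R_0$ larger than this bound and than $\|v^0\|_{\mathcal X}$.

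For small $\al$, Lemmas \ref{angles} and \ref{curvature} show that $v^0\in\OO$. Together with Lemma \ref{velocity}, they show that every solution of \eqref{homotopy} in $\overline\OO$ satisfies (H1)--(H3) strictly. So \eqref{homotopy} has no solution on $\p\OO$. By homotopy invariance of the Leray--Schauder degree, $\mathcal F$ has a fixed point $v\in\OO$. The smallness required of $\al$ does not depend on $t_1$.

\subsection{Higher derivatives}\label{higher}
From now on $v$ is this fixed point. Constants may depend on $\al$, but not on $t_1$. The quantities
\[
Y_j=\sup_{s,t}\rho^{j-3/2}\|\p_s^jz\|_{L^2(I)},\qquad2\le j\le n,
\]
are finite, and $Y_2\ls1$. We prove by induction that $Y_j\ls1$. Let $j\ge3$, and assume the bound at lower orders. Call a quantity \emph{negligible} if, for every $\eta>0$, it is at most $\eta Y_j+C_\eta$.

Near a given point we rescale length by $\rho$ and time by $\rho^\al$. Then $\p_s^lz$ is bounded for $1\le l\le j-2$. The derivative $\p_s^{j-1}z$ is bounded in $L^2_{\rm loc}$ and is $O(1+Y_j^{1/2})$ pointwise. Also $|T-T'|\ls r^{1/2}$.

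Differentiating $|T|^2=1$ expresses $\p_s^lz\cdot T$ through lower derivatives, and shows that $\p_s^jz\cdot T$ is negligible in $L^2$. So it suffices to estimate $\kk=\p_s^jz\cdot N$. We split integrals with a smooth cutoff $\chi((s-s')/r_1)$, where $r_1$ is small, into a near part and a far part.

\begin{lemma}\label{time}
Let $p\ge1$ and $q\ge0$. Then $\sup\rho^{q-1+p\al}|\p_s^q\p_t^pz|$ is bounded if $p+q<j$, and negligible if $p+q=j$.
\end{lemma}

\begin{proof}
We use induction on $p$. For $p\ge0$, the function $\p_t^{p+1}z$ is a linear combination of terms $\mathcal J(s)-\mathcal J(0)$, where
\[
\mathcal J(s)=\int D^mK(z-z')\big[\Delta\p_t^{p_1}z,\dots,\Delta\p_t^{p_m}z\big]\,\p_{s'}\p_t^{p_0}z'\,ds'.
\]
Here $\Delta f=f-f'$ and $p_0+\dots+p_m=p$.

If $q=0$, we argue as for \eqref{acc}, using $|\p_s\p_t^{p_l}z|\ls\rho^{-p_l\al}$. The integrand is $O((r^{-\al}+|s'|^{-\al})|s'|^{-p\al})$ for $|z'|\le2$, and $O(|z'|^{-1-\al})$ for $|z'|\ge2$. In the case $p=j-1$, a single factor may be negligible rather than bounded.

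Let $q\ge1$ and $p+q\le j-1$. In the far part, we differentiate in $s$ only. The resulting integrand is $O_{r_1}((1+r)^{-1-\al}(1+|s'|^{-p\al}))$. It has an additional factor $1+Y_j^{1/2}$ only if $q=j-1$.

In the near part we apply $\D^q$. The result is bounded by a sum of integrals
\begin{equation}\label{product}
\int_{r\le r_1}r^{-\al}\prod_lF_l\,ds'.
\end{equation}
Each $F_l$ is the value at $s'$, or the mean over the arc, of some $|\p_s^{q_l+1}\p_t^{p_l}z|$, and $\sum(p_l+q_l)=p+q$. If $F$ is the value or the mean of $|f|$, then $\int_{r\le r_1}r^{-\al}F\,ds'\ls r_1^{1/2-\al}\|f\|_{L^2}$.

If $p+q\le j-2$, all factors are bounded except possibly one, $\p_s^{j-1}z$. So \eqref{product} is bounded. If $p+q=j-1$, there are two cases.
\begin{itemize}
\item One factor has total order $j$ and the others equal one. Then \eqref{product} is $O(r_1^{1/2-\al}Y_j)$, or is negligible by induction.
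\item At most two factors are $\p_s^{j-1}z$ and the others are bounded. Then \eqref{product} is $O(1+Y_j^{1/2})$.
\end{itemize}
Since $r_1$ is arbitrary, the lemma follows.
\end{proof}

At a source point, freeze the time and relabel the particles by arclength at that time, so that $z(s(\g),\hat t(\g))=Z(\g)$. Differentiate $l$ times. By \eqref{source}, this expresses
\[
s_\g^l\,\p_s^lz+(\p_\g^ls)\,T
\]
as a polynomial in lower derivatives of $s$ and $z$ and in the quantities of Lemma \ref{time}. It is linear in those of total order $l$. The normal and tangential components determine $\p_s^lz$ and $\p_\g^ls$. By induction on $l$, these are bounded for $l<j$. Hence $\kk$ is negligible on the source.

We now derive the equation for $\kk$. In what follows, $\approx$ means equality up to a term that is negligible in $L^2(I)$. From $[\p_t,\p_s]=-\mathsf a\p_s$ we get
\[
\p_t\p_s^jz=\p_s^jv-\sum_{l=0}^{j-1}\binom j{l+1}\p_s^l\mathsf a\;\p_s^{j-l}z.
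\]
The term $l=j-1$ is tangential. For $1\le l\le j-2$, Lemma \ref{time} shows that $\p_s^l\mathsf a$ is negligible pointwise, while $\p_s^{j-l}z$ is bounded in $L^2$. Also $\dot N=-(v_s\cdot N)T$. Therefore
\[
\dot\kk\approx\p_s^ju\cdot N-j\mathsf a\kk.
\]

The far part of $\p_s^ju\cdot N$ equals
\[
\p_s^jz\cdot\int(1-\chi)\nabla K\,(T'\cdot N)\,ds',
\]
up to a term of size $O_{r_1}(1)$ in $L^2$. Removing the cutoff changes the integral by $O(r_1^{1/2-\al})$. Since $\dv u=0$, the full integral is $(v_s\cdot N)T-\mathsf aN$. So the far part contributes $-\mathsf a\kk$.

The near part is $\int\chi\,\D^j(KT')\cdot N\,ds'$. It contains three kinds of terms.
\begin{itemize}
\item The term $\nabla K\cdot\Delta\p_s^jz\,(T'\cdot N)$ has kernel $O(r^{-1/2-\al})$. It contributes $O(r_1^{1/2-\al}Y_j)$ in $L^2$.
\item The term $K\,\p_{s'}^{j+1}z'\cdot N$ is integrated by parts. It gives $\int\chi\mathsf A\kk'\,ds'$, up to an error $O(r_1^{1/2-\al}Y_j)+O_{r_1}(1)$. Another integration by parts shows that $\int_I(1-\chi)\mathsf A\kk'\,ds'$ is negligible.
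\item All other terms have the form \eqref{product}, with $p_l=0$, $q_l\le j-1$ and $\sum q_l=j$. Suppose that one factor is $\p_s^jz$. Then one other is $\p_s^2z$, and the rest equal one. At least one of these two is a mean, and so is at most $r^{-1/2}$ times an $L^2$ norm. Estimating the other in $L^2$ gives $O(r_1^{1/2-\al}Y_j)$. In the remaining case, at most three factors are $\p_s^{j-1}z$ and the rest are bounded. Estimating one of them in $L^2$ and the others pointwise gives $O(r_1^{1-\al}(1+Y_j))$.
\end{itemize}
Since $r_1$ is arbitrary, we conclude that
\[
\dot\kk\approx-(j+1)\mathsf a\kk+\int_I\mathsf A\kk'\,ds'.
\]
Lemma \ref{energy} now applies with $\mathcal R_1=0$ and $\Theta$ negligible. So $Y_j$ is itself negligible. As it is finite, $Y_j\ls1$.

\subsection{The limit $t_1\to0$}
The frame velocity $u(0,t)$ is bounded, by \eqref{ubound}. Undoing the translation, we obtain a solution $-\chi_{D(t)}$ of the regularized equation on $[t_1,t_0]$, with $\ep=\la(t_1)$. Its length and arc-chord constant are bounded uniformly. Summing over dyadic ranges of $\rho$ gives
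\[
\int_\Gamma|\p_s^jz|^2\,ds\ls\la(t)^{3-2j}\qquad(2\le j\le n).
\]

Let $t_1\to0$. These solutions are weakly equicontinuous in time, and at each time their boundaries are precompact in $C^1$. By \eqref{ubound}, a subsequence converges to a patch solution of \eqref{eq} on $(0,t_0]$ with the same bounds. The estimates (a) and (c) of Lemma \ref{angles} pass to the limit.

By those estimates, the tangent turns by a fixed angle along an arc of length $C\la(t)$ ending at the distinguished particle. The Cauchy--Schwarz inequality gives $\int\ka^2\,ds\gtrsim1/\la(t)$.

As $t\to0$, the patches converge weakly, since the velocity is bounded. Their boundaries converge uniformly, by the bounds on length and arc-chord constant. In the limit, $|\vt|\ls\al^{1/4}$ on one side of the distinguished particle, and $|\vt+\pi/2|\ls\al^{1/4}$ on the other. Hence $\chi_{D(t_0-t)}$, with $t_*=t_0$, has all the properties stated in Theorem \ref{corner}. \qed

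\begin{thebibliography}{99}
\bibitem{BC} H. Bahouri, J.-Y. Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Ration. Mech. Anal. 127 (1994).
\bibitem{BeC} A. Bertozzi, P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. 152 (1993).
\bibitem{Br} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws}, Oxford University Press, 2000.
\bibitem{Ch} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).
\bibitem{CS} S. Chen, Y. Sun, \emph{On SQG patches with $H^2$ regularity}, arXiv:2611.31923.
\bibitem{CFMR} D. C\'ordoba, M. Fontelos, A. Mancho, J. Rodrigo, \emph{Evidence of singularities for a family of contour dynamics equations}, Proc. Natl. Acad. Sci. USA 102 (2005).
\bibitem{De} S. Denisov, \emph{The sharp corner formation in 2D Euler dynamics of patches: infinite double exponential rate of merging}, Arch. Ration. Mech. Anal. 215 (2015).
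\bibitem{El} T. Elgindi, \emph{Finite-time singularity formation for $C^{1,\al}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. 194 (2021).
\bibitem{EJ} T. Elgindi, I.-J. Jeong, \emph{On singular vortex patches, I: Well-posedness issues}, arXiv:1903.00833.
\bibitem{EJo} T. Elgindi, M. J. Jo, \emph{Cusp formation in vortex patches}, arXiv:2504.02705.
\bibitem{G} F. Gancedo, \emph{Existence for the $\al$-patch model and the QG sharp front in Sobolev spaces}, Adv. Math. 217 (2008).
\bibitem{GP} F. Gancedo, N. Patel, \emph{On the local existence and blow-up for generalized SQG patches}, Ann. PDE 7 (2021); arXiv:1811.00530.
\bibitem{GSP} J. G\'omez-Serrano, M. Pasquariello, \emph{Self-similar solutions for the gSQG patch equations}, arXiv:2610.32857.
\bibitem{ISG} D. Iftimie, T. Sideris, P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations 24 (1999).
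\bibitem{JZ} J. Jeon, A. Zlato\v s, \emph{Well-posedness and finite time singularity for touching g-SQG patches on the plane}, arXiv:2509.01687.
\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao, A. Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. 184 (2016).
\bibitem{KS} A. Kiselev, V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).
\bibitem{KYZ} A. Kiselev, Y. Yao, A. Zlato\v s, \emph{Local regularity for the modified SQG patch equation}, Comm. Pure Appl. Math. 70 (2017).
\bibitem{MTXX} Q. Miao, C. Tan, L. Xue, Z. Xue, \emph{Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane}, arXiv:2410.19273.
\bibitem{R} J. Rodrigo, \emph{On the evolution of sharp fronts for the quasi-geostrophic equation}, Comm. Pure Appl. Math. 58 (2005).
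\bibitem{S} S. Schochet, \emph{The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations 20 (1995).
\bibitem{Z} A. Zlato\v s, \emph{Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, arXiv:2305.02427.
\end{thebibliography}

\end{document}
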